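\documentclass[11pt]{amsart}
\usepackage[margin=30truemm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\lct}{\operatorname{lct}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\hvol}{\widehat{\operatorname{vol}}}
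\newcommand{\dv}{\operatorname{div}}
\newcommand{\Exc}{\operatorname{Exc}}

\title{Boundedness of the degrees of generators of adjoint rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the adjoint ring of a smooth complex projective variety with an ample divisor
is generated in degrees bounded in terms of the dimension alone. This comes from a lower bound,
independent of the variety, for the local volumes of the singularities that occur in the
minimal model program with scaling. The same estimate shows that the canonical ring of a smooth
fourfold of general type is generated in degrees bounded in terms of its Betti numbers.
\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a normal complex projective variety and $D$ a Weil divisor on $X$.
The \textit{section ring} of $D$ is
\[ R(X,D)\coloneqq\bigoplus_{j\geq 0}H^0(X,\cO_X(jD)). \]
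We write $d(X,D)$ for the least $m\geq0$ such that $R(X,D)$ is generated by its elements of degree
at most $m$, and we put $d(X,D)=\infty$ if there is no such $m$.
Suppose that $X$ is smooth and that $L$ is an ample $\bQ$-divisor with $NL$ integral.
Then the \textit{adjoint ring} $R(X,N(K_X+L))$ is finitely generated by \cite{BCHM}.
Cascini and Zhang \cite{CZ} asked for an effective form of finite generation, in which only
numerical and topological invariants appear. For the rings above, the strongest possible answer
would be the finiteness of the set
\[ G(n,N)\coloneqq\left\{\,d(X,N(K_X+L))\ \middle|\
\begin{array}{l}\text{$X$ is smooth and projective of dimension $n$,}\\
\text{$L$ is an ample $\bQ$-divisor with $NL$ integral}\end{array}\right\}. \]

\begin{example}\label{ex:nef}
Suppose that $K_X+L$ is nef. By Koll\'ar's effective base point free theorem \cite{Kollar},
a bounded multiple of $N(K_X+L)$ is free, and a regularity argument then bounds
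$d(X,N(K_X+L))$ in terms of $n$; see Lemma~\ref{lem:generation}.
\end{example}

When $K_X+L$ is pseudo-effective but not nef, this argument has to be carried out on a minimal
model, and the result depends on the Cartier indices of that model.

\begin{example}\label{ex:lowdim}
For $n=2$ the minimal model is smooth, so $G(2,N)$ is finite.
For divisors $K_X+tL$ with $L$ integral and $t$ close to $n$, classical adjunction theory
describes the models explicitly \cite{BS}.
For $n=3$, Cascini and Zhang used the classification of terminal singularities to bound the
indices, and hence the degrees of generators, in terms of the Picard number of $X$
\cite[Theorem 1.1]{CZ}. Their theorem also allows $L$ to be nef and big.
\end{example}

\begin{example}\label{ex:nefbig}
For nef and big $L$, some invariant of $X$ has to enter.
Let $Y$ be a terminal projective threefold with a point $y$ at which $K_Y$ has Cartier index $r$;
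a point of type $\frac1r(1,-1,1)$ will do. Take a resolution $\pi:X\to Y$ and an ample Cartier divisor $H$
with $K_Y+H$ ample, and put $L=\pi^*H$. Then $R(X,K_X+L)=R(Y,K_Y+H)$.
A multiple of $K_Y+H$ is free, so any set of homogeneous generators contains an element of positive degree whose
divisor misses $y$. The degree of this element is divisible by $r$. Hence $d(X,K_X+L)\geq r$.
\end{example}

Is $G(n,N)$ finite for all $n$ and $N$? The polarized varieties involved are far from forming a
bounded family, and in higher dimensions there is no classification of terminal singularities
to rely on. Nevertheless the answer is yes, even in the presence of a boundary.

\begin{thmintro}\label{th:A}
For all positive integers $n$ and $N$, there is an integer $m$ with the following property.
Let $X$ be a smooth projective variety of dimension $n$, let $\Delta$ be a $\bQ$-divisor with
simple normal crossing support and coefficients in $[0,1)$, and let $L$ be an ample $\bQ$-divisor.
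If $N\Delta$ and $NL$ are integral, then
\[ d(X,N(K_X+\Delta+L))\leq m. \]
In particular, the set $G(n,N)$ is finite.
\end{thmintro}

It follows that the stable base locus of $K_X+\Delta+L$ is the base locus of the single linear system
$|m!\,N(K_X+\Delta+L)|$. The integer $m$ is explicit (Remark~\ref{rmk:explicit}), and a version for
singular $X$ is given in Theorem~\ref{th:general}.

Here is the idea of the proof. The Cartier index at a klt point is bounded once the local volume is bounded
from below \cite{XZ1}, so we have to estimate local volumes on a minimal model $X'$.
We first rewrite $K_X+L$ as a multiple of $K_X+sH$, where $H$ is very ample and $s>0$ depends only on
$n$ and $N$. Let $E$ be a divisor over a point of $X'$, and choose a point $x$ in its center on $X$.
We keep only enough sections of $kH$ to represent the jets of order less than $k$ at $x$.
There are about $k^n/n!$ of them, whatever $X$ is, and they cannot vanish to high order along $E$.
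Since discrepancies do not decrease in the minimal model program, this remains true on $X'$, and it gives
the required lower bound.

The estimate applies to all the intermediate models as well. Recall that in a minimal model program
$X=X_0\dashrightarrow X_1\dashrightarrow\cdots$ with scaling of $L$, the $i$-th \textit{threshold} $\lambda_i$ is
the least $\lambda\geq0$ such that $K_{X_i}+\lambda L_i$ is nef, where $L_i$ is the strict transform of $L$.

\begin{thmintro}\label{th:B}
For every positive integer $n$ and rational number $t>0$, there are a positive integer $r$ and a finite set
$\Lambda\subset\bQ$ with the following property. Let $X$ be a smooth projective variety of dimension $n$ and
$L$ an ample integral divisor, and consider a $K_X$-minimal model program with scaling of $L$.
If $\lambda_i\geq t$, then
\begin{enumerate}
\item $rD$ is Cartier for every Weil divisor $D$ on $X_i$; and
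\item $\lambda_i\in\Lambda$.
\end{enumerate}
\end{thmintro}

For the first threshold, (2) is a consequence of the rationality theorem. For the threshold at which a Mori fiber space is
reached, it is Fujita's spectrum conjecture, proved by Di Cerbo \cite{DiCerbo}.

The estimate can also be applied to one step of an arbitrary minimal model program at a time. In every dimension $n$, this bounds
the Cartier indices after $k$ steps in terms of $n$ and $k$ (Proposition~\ref{prop:ksteps}).
As a consequence, the theorem of Cascini and Zhang extends to dimension four.

\begin{thmintro}\label{th:C}
Let $X$ be a smooth projective fourfold. There are positive integers $r$ and $m$, depending only on
the Betti numbers $b_2(X)$ and $b_4(X)$, such that the following hold.
\begin{enumerate}
\item If $X'$ is obtained from $X$ by steps of a $K_X$-minimal model program, then $rD$ is Cartier for every
Weil divisor $D$ on $X'$.
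\item Let $(X,B)$ be a klt pair such that $B$ is nef and $NB$ is integral. If $B$ or $K_X+B$ is big, then
$d(X,N(K_X+B))\leq m$.
\end{enumerate}
In particular, $d(X,K_X)\leq m$ if $X$ is of general type.
\end{thmintro}

We do not obtain the analogue of Theorem~\ref{th:C} in dimension five or more.

\begin{remark}\label{rmk:earlier}
The closest earlier work is that of Han, Qi and Zhuang \cite{HQZ}. They bound the Cartier indices in all minimal
model programs of a fixed klt pair with big boundary, and the method of carrying a linear series along the program in
order to estimate local volumes is theirs. Their bound depends on the initial pair. Its explicit form, as used in
\cite{HLZ}, involves the volume and the degree of the boundary. We remove this dependence for ample
boundaries by choosing the linear series separately for each valuation.
Uniform very ampleness was used in a similar spirit by J.~Zhang \cite{Zhang} to bound the weighted volume of a
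smooth polarized Fano fibration from below. The passage from Cartier indices to generators follows \cite{CZ}.
\end{remark}

Section~\ref{sec:prelim} contains the local estimate on jets, in \S\ref{ss:jets}, and the facts on section rings
that we use. In Section~\ref{sec:models} we recall the relevant notions from the minimal model program and estimate the
local volumes of the models it produces. Theorems~\ref{th:A}, \ref{th:B} and \ref{th:C} are proved in
Section~\ref{sec:main}.

\section{Preliminaries}\label{sec:prelim}

We work over $\bC$ and use the terminology of \cite{KM}. Boundaries are effective $\bQ$-divisors.
The log discrepancy of a prime divisor $E$ over a pair $(X,\Delta)$ is denoted by $A_{X,\Delta}(E)$.

\subsection{Local volumes and jets}\label{ss:jets}
Let $(X,\Delta)$ be a klt pair of dimension $n\geq1$ and $x\in X$ a closed point. Write $\cO=\cO_{X,x}$, and let $\fm$ be its
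maximal ideal. For a prime divisor $E$ over $X$ whose center contains $x$, put
\[ \fa_\lambda(E)\coloneqq\{g\in\cO\mid \ord_E g\geq\lambda\}. \]
The log canonical threshold $\lct(\fa)$ of a nonzero ideal $\fa\subset\fm$ is the minimum of
$A_{X,\Delta}(E)/\ord_E\fa$ over all such $E$. The \textit{local volume} is
\[ \hvol(x,X,\Delta)\coloneqq\inf_E A_{X,\Delta}(E)^n\vol(E),\qquad
\vol(E)\coloneqq\limsup_{\lambda\to\infty}\frac{\dim\cO/\fa_\lambda(E)}{\lambda^n/n!}, \]
where now $E$ runs over the prime divisors with center equal to $x$. The original definition \cite{Li} allows all real
valuations and gives the same number \cite{LX}. We say that $(X,\Delta)$ has \textit{local volumes at least
$\varepsilon$} if $\hvol(x,X,\Delta)\geq\varepsilon$ for every closed point $x$.
The following facts will be used.

\begin{enumerate}
\item[(V1)] If $X$ is smooth at $x$, then $\hvol(x,X,0)=n^n$ \cite{Li}.
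\item[(V2)] For every $\fm$-primary ideal $\fa$, with Hilbert--Samuel multiplicity $e(\fa)$, we have
$\lct(\fa)^ne(\fa)\geq\hvol(x,X,\Delta)$ \cite{Liu}.
\item[(V3)] The Cartier index at $x$ of a $\bQ$-Cartier Weil divisor is at most $n^n/\hvol(x,X,\Delta)$
\cite[Corollary 1.4]{XZ1}. Thus, if the local volumes are at least $\varepsilon$, then
$\lfloor n^n/\varepsilon\rfloor!\,D$ is Cartier for every $\bQ$-Cartier Weil divisor $D$ on $X$.
\item[(V4)] If $\fc_1,\fc_2,\ldots$ are $\fm$-primary ideals with $\fc_k\fc_l\subset\fc_{k+l}$, then
\[ \lim_{k\to\infty}\frac{\dim\cO/\fc_k}{k^n/n!}=\lim_{k\to\infty}\frac{e(\fc_k)}{k^n}, \]
and both limits exist \cite[Theorem 3.8]{LM}, \cite{Cutkosky}.
\end{enumerate}

The next inequality is a known consequence of the summation formula for multiplier ideals \cite{Mustata,Takagi}.
We give a direct proof for pairs.

\begin{lemma}\label{lem:lct}
For nonzero ideals $\fa,\fb\subset\fm$, we have $\lct(\fa+\fb)\leq\lct(\fa)+\lct(\fb)$. Moreover, $\lct(\fm)\leq n$.
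\end{lemma}
\begin{proof}
Put $t=\lct(\fa)+\lct(\fb)$, and suppose that $\lct(\fa+\fb)>t$. After shrinking $X$, take a log resolution
$\pi:W\to X$ of $(X,\Delta)$ and of $\fa$, $\fb$ and $\fa+\fb$. Write $K_W+\Delta_W=\pi^*(K_X+\Delta)$ and
\[ \fa\cO_W=\cO_W(-F_1),\qquad\fb\cO_W=\cO_W(-F_2),\qquad(\fa+\fb)\cO_W=\cO_W(-F). \]
The divisors $F_1-F$ and $F_2-F$ are effective and have disjoint supports.

For $\lambda\in[0,t]$, let $S_\lambda$ be the set of prime divisors on $W$ that meet $\pi^{-1}(x)$ and have coefficient at
least $1$ in $\Delta_W+\lambda F_1+(t-\lambda)F_2$. This set is nonempty, because $\lambda\geq\lct(\fa)$ or
$t-\lambda\geq\lct(\fb)$. Every prime divisor that meets $\pi^{-1}(x)$ has coefficient less than $1$ in $\Delta_W+tF$.
Hence each member of $S_\lambda$ is a component of $F_1-F$ or of $F_2-F$.
Let $I_i$ be the set of $\lambda$ for which $S_\lambda$ contains a component of $F_i-F$. Then $I_1\cup I_2=[0,t]$,
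$t\in I_1$ and $0\in I_2$. Each $I_i$ is a finite union of closed intervals with rational endpoints, so there is a
rational number $\lambda\in I_1\cap I_2$. For this $\lambda$, the union of the members of $S_\lambda$ meets $\pi^{-1}(x)$
in a disconnected set. As $-F_1$ and $-F_2$ are $\pi$-nef, this contradicts the connectedness theorem
\cite[Theorem 5.48]{KM}.

For the last assertion, take a reduction $(g_1,\ldots,g_n)$ of $\fm$. It has the same threshold as $\fm$, and each
principal ideal $(g_i)$ has threshold at most $1$.
\end{proof}

The following estimate says that a definite proportion of the jets at $x$ vanish to low order along any given divisor.
The constant does not depend on the divisor.

\begin{proposition}\label{prop:jets}
Let $E$ be a prime divisor over $X$ whose center contains $x$, and put $A=A_{X,\Delta}(E)$. Then
\[ \liminf_{k\to\infty}\frac{\dim\cO/(\fm^k+\fa_{kA}(E))}{k^n/n!}\geq\frac{\hvol(x,X,\Delta)}{(2n+2)^n}. \]
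\end{proposition}
\begin{proof}
Put
\[ \fb_k=\fm^k+\fa_{kA}(E),\qquad \fc_k=\sum_{i=0}^k\fm^i\,\fa_{(k-i)A}(E). \]
These ideals are $\fm$-primary, and they satisfy $\fc_k\fc_l\subset\fc_{k+l}$, $\fb_k\subset\fc_k$ and
$\fc_{2k}\subset\fb_k$. Testing on $E$ gives $\lct(\fa_{kA}(E))\leq1/k$. By Lemma~\ref{lem:lct},
\[ \lct(\fc_{2k})\leq\lct(\fb_k)\leq\frac{n+1}{k}. \]
Hence (V2) gives $e(\fc_{2k})/(2k)^n\geq\hvol(x,X,\Delta)/(2n+2)^n$. Since $\dim\cO/\fb_k\geq\dim\cO/\fc_k$,
the assertion follows from (V4).
\end{proof}

\begin{remark}
If $X$ is smooth and $\Delta=0$, there is a shorter argument. The inequality $\ord_Eg\leq A\ord_xg$ shows that
$\fa_{kA}(E)\subset\fm^k$, so the limit in Proposition~\ref{prop:jets} equals $1$.
The singular case is needed for Theorem~\ref{th:C}.
\end{remark}

\subsection{Generators of section rings}\label{ss:rings}
Put $c_n\coloneqq2(n+2)!\,(n+2)$. For a projective klt pair $(Y,\Theta)$ of dimension $n$, we have the following three
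standard results.

\begin{enumerate}
\item[(F1)] If $P$ is a nef Cartier divisor and $2P-(K_Y+\Theta)$ is nef and big, then $|c_nP|$ is base point free
\cite[Theorem 1.1]{Kollar}.
\item[(F2)] If $P$ is a $\bQ$-Cartier Weil divisor and $P-(K_Y+\Theta)$ is nef and big, then $H^i(Y,\cO_Y(P))=0$ for $i>0$
\cite[Theorem 1-2-5, Remark 1-2-6]{KMM}.
\item[(F3)] Every $(K_Y+\Theta)$-negative extremal ray is spanned by a curve $C$ with $0<-(K_Y+\Theta)\cdot C\leq2n$
\cite[Theorem 3.7]{KM}.
\end{enumerate}

We use Mumford's regularity argument in the form below, which does not require ampleness.

\begin{lemma}\label{lem:koszul}
Let $Y$ be a projective variety of dimension $n$, $M$ a globally generated line bundle, and $\cF$ a coherent sheaf.
If $H^i(Y,\cF\otimes M^{-i-1})=0$ for $1\leq i\leq n$, then
\[ H^0(Y,M)\otimes H^0(Y,\cF\otimes M^{-1})\longrightarrow H^0(Y,\cF) \]
is surjective.
\end{lemma}
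\begin{proof}
Choose $n+1$ sections of $M$ without a common zero, and put $V=\bC^{n+1}$. The Koszul complex
\[ 0\to\Lambda^{n+1}V\otimes M^{-n-1}\to\cdots\to\Lambda^2V\otimes M^{-2}\to V\otimes M^{-1}\to\cO_Y\to0 \]
is an exact complex of vector bundles, so it stays exact after tensoring with $\cF$.
Split the resulting complex into short exact sequences. The assumed vanishing shows that its last nonzero map is surjective on
global sections.
\end{proof}

\begin{lemma}\label{lem:generation}
Let $(Y,\Theta)$ be a $\bQ$-factorial projective klt pair of dimension $n$ such that $K_Y+\Theta$ is nef, and assume that
$\Theta$ or $K_Y+\Theta$ is big. Let $G$ be a Weil divisor with $G\sim_\bQ N(K_Y+\Theta)$ for a positive integer $N$.
If $rG$ is Cartier, then
\[ d(Y,G)\leq(n+1)c_nr+1. \]
\end{lemma}
\begin{proof}
There is a klt pair $(Y,\Theta_0)$ such that $jG-(K_Y+\Theta_0)$ is nef and big for all $j\geq2$.
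Indeed, if $K_Y+\Theta$ is big, we take $\Theta_0=\Theta$. If $\Theta$ is big, we write $\Theta\sim_\bQ H+F$ with $H$ ample and
$F$ effective, and take $\Theta_0=(1-\eta)\Theta+\eta F$ for a small rational number $\eta>0$.

Put $e=c_nr$. By (F1), the line bundle $M=\cO_Y(eG)$ is globally generated. By (F2), we have $H^i(Y,\cO_Y(jG))=0$ for $i>0$ and $j\geq2$.
If $j\geq(n+1)e+2$, then Lemma~\ref{lem:koszul} applies to $\cF=\cO_Y(jG)$. It shows that the part of $R(Y,G)$ of degree $j$ is
spanned by products of elements of degrees $e$ and $j-e$.
\end{proof}

An ample divisor need not have a very ample multiple with coefficient bounded in terms of the dimension.
The next lemma avoids this difficulty by adding a multiple of the canonical divisor.

\begin{lemma}\label{lem:veryample}
Let $(X,\Delta)$ be a projective klt pair of dimension $n$ and $L$ an ample $\bQ$-divisor. Assume that $r(K_X+\Delta)$ and $rL$
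are Cartier, and put
\[ b=(2n+1)r,\qquad s=\frac{1}{(b-1)(n+1)c_nr}. \]
Then there is a very ample divisor $H$ such that
\[ K_X+\Delta+L=\frac{b-1}{b}\,(K_X+\Delta+sH). \]
\end{lemma}
\begin{proof}
By (F3) and the cone theorem, $K_X+\Delta+2nrL$ is nef. Hence $P\coloneqq K_X+\Delta+bL$ is ample.
The divisor $rP$ is Cartier, and $rP-(K_X+\Delta)=(r-1)P+bL$ is ample. Put $M=c_nrP$. By (F1) and (F2),
the system $|M|$ is base point free and $H^i(X,\cO_X(jM))=0$ for $i,j>0$. Lemma~\ref{lem:koszul} shows that
\[ H^0(X,\cO_X(M))\otimes H^0(X,\cO_X((j-1)M))\longrightarrow H^0(X,\cO_X(jM)) \]
is surjective for $j\geq n+2$. Therefore the section ring of the ample divisor $H\coloneqq(n+1)M$ is generated in degree one,
and $H$ is very ample. Finally, $sH=P/(b-1)$, which gives the stated identity.
\end{proof}

\section{Minimal models and their singularities}\label{sec:models}

\subsection{Definitions and properties}
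Let $\phi:X\dashrightarrow X'$ be a birational map of normal projective varieties, with $X'$ $\bQ$-factorial.
Assume that $\phi$ is a \textit{birational contraction}, that is, $\phi^{-1}$ contracts no divisor.
Take a common resolution $p:W\to X$, $q:W\to X'$. For a $\bQ$-Cartier $\bQ$-divisor $D$ on $X$, we say that $\phi$ is
\textit{$D$-nonpositive} if
\begin{equation}\label{eq:nonpositive}
p^*D-q^*\phi_*D\geq0.
\end{equation}
The left side is linear in $D$ and vanishes for principal divisors. So this condition depends only on the
$\bQ$-linear equivalence class of $D$, up to a positive factor. Nonpositive maps can be composed.
For $D=K_X+\Theta$, condition \eqref{eq:nonpositive} says that
\begin{equation}\label{eq:discrepancies}
A_{X',\phi_*\Theta}(E)\geq A_{X,\Theta}(E)\quad\text{for every prime divisor $E$ over $X$.}
\end{equation}
Divisorial contractions and flips of a $(K_X+\Theta)$-minimal model program satisfy \eqref{eq:discrepancies}. For a flip,
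the inequality is strict when the center of $E$ on $X'$ lies in the flipped locus \cite[Lemma 3.38]{KM}.

\begin{lemma}\label{lem:samering}
If $D$ is a $\bQ$-Cartier Weil divisor and $\phi$ is $D$-nonpositive, then $R(X,D)=R(X',\phi_*D)$.
\end{lemma}
\begin{proof}
Let $g$ be a nonzero rational function and $j\geq0$. If $\dv(g)+jD$ is effective, so is its pushforward to $X'$.
Conversely, suppose that $\dv(g)+j\phi_*D$ is effective on $X'$. Pulling back by $q$ and using \eqref{eq:nonpositive}, we see that
$\dv(g)+jp^*D$ is effective on $W$. Now push forward by $p$.
\end{proof}

A \textit{log terminal model} of a projective klt pair $(X,\Theta)$ is, in particular, a $(K_X+\Theta)$-nonpositive birational contraction
$\phi:X\dashrightarrow X'$ onto a $\bQ$-factorial projective variety on which $K_{X'}+\phi_*\Theta$ is nef.
We need two existence results. In both, $K_X+\Theta$ is assumed to be pseudo-effective.

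\begin{enumerate}
\item[(M1)] If $\Theta$ is big, then $(X,\Theta)$ has a log terminal model \cite[Theorem 1.2]{BCHM}.
\item[(M2)] If $X$ is $\bQ$-factorial, $\Theta$ is nef, and $\Theta$ or $K_X+\Theta$ is big, then $(X,\Theta)$ has a log terminal model
that is a composition of steps of a $K_X$-minimal model program \cite[Lemma 2.3]{CZ}.
\end{enumerate}

\subsection{Local volumes of adjoint models}
The next proposition is the main estimate of this article. No degree or volume of $X$ appears in it.

\begin{proposition}\label{prop:key}
Let $(X,\Delta)$ be a projective klt pair of dimension $n$ with local volumes at least $\varepsilon$. Let $H$ be a very ample divisor and
$s\in(0,1]$ a rational number. Let $\phi:X\dashrightarrow X'$ be a $(K_X+\Delta+sH)$-nonpositive birational contraction onto a
$\bQ$-factorial projective variety, and put $\Delta'=\phi_*\Delta$. Then $(X',\Delta')$ is klt and has local volumes at least
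\[ \left(\frac{s}{2n+2}\right)^n\varepsilon. \]
\end{proposition}
\begin{proof}
Let $E$ be a prime divisor over $X$, and put $A=A_{X,\Delta}(E)$ and $A'=A_{X',\Delta'}(E)$.
For $D\in|kH|$, we apply \eqref{eq:discrepancies} to $\Theta=\Delta+\frac skD$ and obtain
\begin{equation}\label{eq:transport}
A'-\frac sk\ord_E(\phi_*D)\geq A-\frac sk\ord_E(D).
\end{equation}
If $D$ does not contain the center of $E$, this gives $A'\geq A>0$. Hence $(X',\Delta')$ is klt.

Now assume that the center of $E$ on $X'$ is a closed point $x'$. Choose a closed point $x$ in the center of $E$ on $X$.
We may replace $H$ by a linearly equivalent divisor whose support misses $x$, so that
$H^0(X,\cO_X(kH))\subset\cO_{X,x}$. As $H$ is very ample, the space $H^0(X,\cO_X(H))$ contains $1$ and a set of generators of
$\fm_x$. Therefore $H^0(X,\cO_X(kH))$ surjects onto $\cO_{X,x}/\fm_x^k$. We can thus choose a subspace
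$V_k\subset H^0(X,\cO_X(kH))$ that maps isomorphically onto
\[ \cO_{X,x}/(\fm_x^k+\fa_{kA}(E)). \]
Let $g\in V_k$ be nonzero, and put $D_g=\dv(g)+kH$. Then $\ord_E(D_g)=\ord_Eg<kA$. By \eqref{eq:transport} and $s\leq1$,
\begin{equation}\label{eq:order}
\ord_E(\phi_*D_g)<\frac ks\,(A'-A+sA)\leq\frac ks\,A'.
\end{equation}

Take $k$ so divisible that $k\phi_*H$ is Cartier, and let $h_k$ be a rational function defining it near $x'$.
The divisor of $gh_k$ near $x'$ is the effective divisor $\phi_*D_g$. So $g\mapsto gh_k$ is a linear map $V_k\to\cO_{X',x'}$.
By \eqref{eq:order}, the induced map
\[ V_k\longrightarrow\cO_{X',x'}/\fa_{kA'/s}(E) \]
is injective. Letting $k\to\infty$ and using Proposition~\ref{prop:jets}, we find
\[ \left(\frac{A'}{s}\right)^n\vol(E)\geq\liminf_{k\to\infty}\frac{\dim V_k}{k^n/n!}\geq\frac{\varepsilon}{(2n+2)^n}, \]
where $\vol(E)$ is computed at $x'$. Since $x'$ and $E$ were arbitrary, the proposition follows.
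\end{proof}

\begin{proposition}\label{prop:uniform}
For positive integers $n$ and $N$ and a real number $\varepsilon>0$, there is a number $\delta=\delta(n,N,\varepsilon)\in(0,\varepsilon]$
with the following property. Let $(X,\Delta)$ be a projective klt pair of dimension $n$ with local volumes at least $\varepsilon$,
and let $L$ be an ample $\bQ$-divisor. Assume that $N\Delta$ and $NL$ are integral.
If $\phi:X\dashrightarrow X'$ is a $(K_X+\Delta+L)$-nonpositive birational contraction onto a $\bQ$-factorial projective variety, then
$(X',\phi_*\Delta)$ is klt and has local volumes at least $\delta$.
\end{proposition}
\begin{proof}
Put $r=N\lfloor n^n/\varepsilon\rfloor!$. By (V3), both $r(K_X+\Delta)$ and $rL$ are Cartier.
Take $s$ and $H$ as in Lemma~\ref{lem:veryample}. Then $s$ depends only on $n$, $N$ and $\varepsilon$, and $\phi$ is
$(K_X+\Delta+sH)$-nonpositive. By Proposition~\ref{prop:key}, we may take $\delta=(s/(2n+2))^n\varepsilon$.
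\end{proof}

The conclusion of Proposition~\ref{prop:uniform} has the same form as its hypothesis, so it can be iterated.

\begin{proposition}\label{prop:ksteps}
For positive integers $n$ and $k$, there is a positive integer $r$ with the following property. If $X'$ is obtained from a smooth projective
variety $X$ of dimension $n$ by at most $k$ divisorial contractions and flips of a $K_X$-minimal model program, then $rD$ is Cartier for every Weil
divisor $D$ on $X'$.
\end{proposition}
\begin{proof}
Let $X=X_0\dashrightarrow X_1\dashrightarrow\cdots\dashrightarrow X'$ be the sequence of steps. Each $X_i$ is $\bQ$-factorial and projective.
Define $\varepsilon_0=n^n$ and $\varepsilon_{i+1}=\delta(n,1,\varepsilon_i)$. We claim that $X_i$ has local volumes at least
$\varepsilon_i$. For $i=0$ this is (V1).

Assume the claim for $i$, and let $f:X_i\to Z$ be the extremal contraction of the next step. For a sufficiently ample Cartier divisor
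$H_Z$ on $Z$, the Weil divisor $L=f^*H_Z-K_{X_i}$ is ample. The divisor $K_{X_i}+L=f^*H_Z$ and its strict transform on $X_{i+1}$ are both
pulled back from $Z$. Hence $X_i\dashrightarrow X_{i+1}$ is $(K_{X_i}+L)$-nonpositive, and Proposition~\ref{prop:uniform} gives the claim for
$i+1$. By (V3), we may take $r=\lfloor n^n/\varepsilon_k\rfloor!$.
\end{proof}

\subsection{The number of steps in dimension four}
The following lemma is a quantitative form of the termination argument of \cite[Theorem 5-1-15]{KMM}.
More general bounds are proved in \cite[Section 4]{HLZ}. We include the short proof of the case that we need.

\begin{lemma}\label{lem:length}
A $K_X$-minimal model program of a smooth projective fourfold $X$ has at most $3b_2(X)+b_4(X)$ birational steps.
\end{lemma}
\begin{proof}
Let $X=X_0\dashrightarrow X_1\dashrightarrow\cdots$ be the program, and write $b_j=b_j(X)$. Each $X_i$ is terminal, and there are at most $b_2$
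divisorial contractions.

Consider a flip $X_i\xrightarrow{f}Z\xleftarrow{f^+}X_{i+1}$, and let $u_i$ be the number of two-dimensional components of
$\Exc(f^+)$. A terminal variety is smooth in codimension two. So the blow-up of such a component gives a divisor $E$ with
\[ A_{X}(E)\leq A_{X_i}(E)<A_{X_{i+1}}(E)=2. \]
Since $X$ is smooth, $E$ is a divisor on $X$. It must therefore have been contracted by an earlier step. The same $E$ cannot
arise from a later flip, because its log discrepancy is at least $2$ from now on. Hence $\sum_iu_i\leq b_2$.

For a projective variety $Y$, let $h(Y)$ be the dimension of the subspace of $H_4(Y,\bQ)$ spanned by the classes of surfaces.
If $Y\to Z$ is a birational morphism of projective varieties, then every surface in $Z$ is the image of a surface in $Y$. Thus $h(Z)\leq h(Y)$,
and the inequality is strict if some surface is contracted. In particular, divisorial contractions do not increase $h$.
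For a flip as above, put $U=X_{i+1}\setminus\Exc(f^+)$, which is also an open subset of $Z$. The restriction from $H_4(X_{i+1},\bQ)$ to the
Borel--Moore homology of $U$ factors through $H_4(Z,\bQ)$. Hence the kernel of $f^+_*$ on $H_4(X_{i+1},\bQ)$ is contained in the image of
$H_4(\Exc(f^+),\bQ)$, which has dimension at most $u_i$. It follows that
\[ h(X_{i+1})\leq h(Z)+u_i\leq h(X_i)+u_i. \]
We also have $\dim\Exc(f)+\dim\Exc(f^+)\geq3$ by \cite[Lemma 5-1-17]{KMM}. So if $u_i=0$, then $f$ contracts a surface, and
$h(X_{i+1})<h(X_i)$.

Consequently there are at most $b_2$ flips with $u_i>0$, and at most $h(X)+\sum_iu_i\leq b_4+b_2$ flips with $u_i=0$.
\end{proof}

\section{Main results}\label{sec:main}

We begin with the general form of Theorem~\ref{th:A}, in which smoothness is replaced by a bound on the local volumes.

\begin{theorem}\label{th:general}
For positive integers $n$ and $N$ and a real number $\varepsilon>0$, there is an integer $m$ with the following property.
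Let $(X,\Delta)$ be a projective klt pair of dimension $n$ with local volumes at least $\varepsilon$, and let $L$ be an ample $\bQ$-divisor.
If $N\Delta$ and $NL$ are integral, then $d(X,N(K_X+\Delta+L))\leq m$.
\end{theorem}
\begin{proof}
Put $D=N(K_X+\Delta+L)$. If $D$ is not pseudo-effective, then $R(X,D)=\bC$, and there is nothing to prove.
Otherwise, choose an effective divisor $\Gamma\sim_\bQ L$ such that $(X,\Delta+\Gamma)$ is klt. By (M1), this pair has a log terminal model
$\phi:X\dashrightarrow X'$. The map $\phi$ is $D$-nonpositive. By Proposition~\ref{prop:uniform}, the pair $(X',\phi_*\Delta)$ has local volumes at
least $\delta=\delta(n,N,\varepsilon)$. Put $r=\lfloor n^n/\delta\rfloor!$. Then $r\phi_*D$ is Cartier by (V3).

The pair $(X',\Theta)$ with $\Theta=\phi_*(\Delta+\Gamma)$ is klt, the divisor $\Theta$ is big, and
$\phi_*D\sim_\bQ N(K_{X'}+\Theta)$ is nef. Lemmas~\ref{lem:samering} and \ref{lem:generation} now give
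\[ d(X,D)=d(X',\phi_*D)\leq(n+1)c_nr+1. \qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:A}]
The coefficients of $\Delta$ are at most $1-1/N$, and $(X,\lceil\Delta\rceil)$ is log canonical. Hence
$A_{X,\Delta}(E)\geq A_X(E)/N$ for every prime divisor $E$ over $X$. By (V1), the pair $(X,\Delta)$ has local volumes at least $(n/N)^n$.
Apply Theorem~\ref{th:general} with $\varepsilon=(n/N)^n$.
\end{proof}

\begin{remark}\label{rmk:explicit}
All the constants above are explicit, although far from optimal. For $N=1$ we have $s=1/(2n(n+1)c_n)$, and the proof gives
\[ d(X,K_X+L)\leq(n+1)c_n\cdot I_n!+1,\qquad I_n=\bigl(4n(n+1)^2c_n\bigr)^n. \]
\end{remark}

\begin{remark}
Multigraded adjoint rings admit no bound of this kind. Let $X$ be the blow-up of $\bP^2$ at a point, with line class $h$ and exceptional
curve $e$. The divisors $L_1=\frac12(7h-e)$ and $L_2=(k+5)h-(k+1)e$ are ample for every $k\geq1$. Put
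\[ D_1=2(K_X+L_1)=h+e,\qquad D_2=K_X+L_2=(k+2)h-ke. \]
Every section of a positive multiple of $D_1$ vanishes on $e$, whereas $kD_1+D_2=(2k+2)h$ is free. Hence
$\bigoplus_{i,j\geq0}H^0(X,\cO_X(iD_1+jD_2))$ needs a generator of degree $(k,1)$.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{th:B}]
Assume that $\lambda_i\geq t$. For $j\leq i$ we have $\lambda_j\geq t$, and the program selects an extremal ray $R_j$ on $X_j$ with
\[ K_{X_j}\cdot R_j<0,\qquad(K_{X_j}+\lambda_jL_j)\cdot R_j=0. \]
Let $j<i$. In the expression
\[ K_{X_j}+tL_j=\Bigl(1-\frac t{\lambda_j}\Bigr)K_{X_j}+\frac t{\lambda_j}(K_{X_j}+\lambda_jL_j), \]
the last term is pulled back from the target of the contraction of $R_j$, up to $\bQ$-linear equivalence. So $X_j\dashrightarrow X_{j+1}$ is
$(K_{X_j}+tL_j)$-nonpositive. Therefore $X\dashrightarrow X_i$ is $(K_X+tL)$-nonpositive.
Let $N$ be the denominator of $t$. By Proposition~\ref{prop:uniform}, applied to the ample $\bQ$-divisor $tL$, the variety $X_i$ has local volumes at least
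$\delta=\delta(n,N,n^n)$. By (V3), assertion (1) holds with $r=\lfloor n^n/\delta\rfloor!$.

By (F3), the ray $R_i$ is spanned by a curve $C$ with $0<-K_{X_i}\cdot C\leq2n$. In the fraction
\[ \lambda_i=\frac{-rK_{X_i}\cdot C}{rL_i\cdot C}, \]
the numerator is a positive integer not exceeding $2nr$. As $\lambda_i\geq t$, the denominator is a positive integer not exceeding $2nr/t$.
Only finitely many such fractions exist, which proves (2).
\end{proof}

\begin{remark}
By \cite[Theorem 1.3]{XZ2}, a lower bound on the local volume also bounds the multiplicity and the embedding dimension.
These invariants are therefore uniformly bounded on the varieties in Theorem~\ref{th:B} and Proposition~\ref{prop:ksteps}.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{th:C}]
By Lemma~\ref{lem:length}, assertion (1) follows from Proposition~\ref{prop:ksteps} with $n=4$ and $k=3b_2(X)+b_4(X)$.
Let $r$ be the resulting integer.

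For (2), put $D=N(K_X+B)$. We may assume that $D$ is pseudo-effective. By (M2), the pair $(X,B)$ has a log terminal model
$\phi:X\dashrightarrow X'$ that is a composition of steps of a $K_X$-minimal model program. By (1), the divisor $r\phi_*D$ is Cartier.
Bigness is preserved by $\phi_*$, so Lemma~\ref{lem:generation} applies to $(X',\phi_*B)$. Together with Lemma~\ref{lem:samering}, it gives
\[ d(X,D)=d(X',\phi_*D)\leq5c_4r+1. \]
The last assertion of the theorem is the case $B=0$, $N=1$.
\end{proof}

\end{document}
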